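\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate{label={\normalfont (\roman*)}}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainresult}{Theorem}

\renewcommand{\subset}{\subseteq}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\reach}{\preccurlyeq}

\begin{document}

\title{Well-quasi-ordering the infinitely edge-connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the infinitely edge-connected graphs with fewer than $\aleph_\omega$ vertices are well-quasi-ordered by weak immersion. If every edge may be used finitely often, then the same is true of all graphs with fewer than $\aleph_\omega$ vertices.

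In both results the bound $\aleph_\omega$ is best possible, whatever the size of the continuum. We also construct a graph of order $\aleph_\omega$ whose only weak immersion in itself is the identity. This answers a question of Andreae.
\end{abstract}

\maketitle

\section{Introduction}

\noindent In 1965, Nash-Williams~\cite{NW65} conjectured that immersion well-quasi-orders all graphs, finite or infinite. Robertson and Seymour~\cite{RS} proved this for finite graphs and weak immersions. For very large graphs, the conjecture was refuted by Andreae~\cite{A03}:

\begin{theorem}\label{thm:Andreae}
The graphs whose order is the first limit cardinal above the continuum are not well-quasi-ordered by immersion.
\end{theorem}

Is such a large cardinal needed? For the minor relation it is not: Thomas~\cite{Thomas} found a counterexample of size continuum, and Komj\'ath~\cite{Komjath} found one of size~$\aleph_1$. For immersions, Barnes and Oporowski~\cite{BO} point out that the problem is open at all smaller cardinalities. Knappe and Kurkofka~\cite{KK} met it when they studied the immersion-minimal infinitely edge-connected graphs. As they observe, without a well-quasi-ordering theorem there is no general reason for such a class to have a finite list of minimal members. They found the list for the class of all infinitely edge-connected graphs by a direct argument. The corresponding lists for minors were found in~\cite{Kurkofka} and, for uncountable edge-connectivity, in~\cite{PRS}.

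In this paper we prove a well-quasi-ordering theorem for infinite graphs under weak immersion, and we determine the exact cardinal at which it fails.

Suppose that we map the vertices of a graph $H$ injectively to vertices of a graph~$G$, and every edge of $H$ to a path in $G$ between the images of its ends. This is a \emph{weak immersion} if the paths are pairwise edge-disjoint, and a \emph{strong immersion} if moreover none of their inner vertices is the image of a vertex of~$H$. We call it a \emph{near-immersion} if every edge of $G$ lies on only finitely many of the paths. The \emph{edge-blocks} of a graph are the maximal sets of vertices no two of which can be separated by finitely many edges.

\begin{mainresult}\label{main:wqo}
Let $G_0,G_1,\ldots$ be graphs, each with fewer than $\aleph_\omega$ vertices.
\begin{enumerate}
\item There are $i<j$ such that $G_i$ has a near-immersion in~$G_j$.
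\item If the graphs are infinitely edge-connected, or more generally if each has only finitely many edge-blocks, then there are $i<j$ such that $G_i$ has a weak immersion in~$G_j$.
\end{enumerate}
\end{mainresult}

Thus \emph{every} class of infinitely edge-connected graphs of order less than $\aleph_\omega$ contains finitely many graphs such that each member of the class weakly immerses one of them. For infinitely edge-connected graphs we obtain a better-quasi-ordering, and the proof does not use the graph minor series. The more general form of~(ii) contains the theorem of Robertson and Seymour and relies on its labelled version. We also show that the infinitely edge-connected graphs without a subdivided infinite clique, such as the planar ones, are well-quasi-ordered by weak immersion without any bound on their order.

In general, however, the bound cannot be improved:

\begin{mainresult}\label{main:antichain}
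There are $\aleph_1$ infinitely edge-connected graphs of order $\aleph_\omega$ none of which has a near-immersion in another.
\end{mainresult}

\noindent If $2^{\aleph_0}<\aleph_\omega$, then the graphs of Theorem~\ref{thm:Andreae} also have order~$\aleph_\omega$. Theorem~\ref{main:antichain} needs no such assumption, so the threshold does not depend on the continuum.

Oporowski~\cite{Oporowski} constructed an infinite graph that is not a proper minor of itself. Andreae~\cite{A08} did the same for strong immersions, and asked whether there is such a graph for weak immersions. We show that there is:

\begin{mainresult}\label{main:rigid}
There is a graph of order $\aleph_\omega$ whose only weak immersion in itself is the identity.
\end{mainresult}

We do not settle whether all countable graphs are well-quasi-ordered by weak immersion, and we do not prove a version of Theorem~\ref{main:wqo} for strong immersions.

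Section~\ref{sec:tools} fixes our notation and states the results that we use. Theorems~\ref{main:antichain} and~\ref{main:rigid} are proved in Section~\ref{sec:anti}, and Theorem~\ref{main:wqo} in Section~\ref{sec:wqo}.

\section{Tools and terminology}\label{sec:tools}

\noindent For graphs we follow~\cite{Diestel}, and for set theory~\cite{Jech}. Graphs are simple and non-empty. Multigraphs may have parallel edges but no loops.

\subsection{Cuts and immersions}

We write $H\le G$ if $H$ has a weak immersion in~$G$, and $H\lesssim G$ if it has a near-immersion in~$G$. Both relations make sense for multigraphs. Both are transitive, since every walk contains a path between its ends.

For a set $S$ of vertices, $\delta_G(S)$ is the set of edges of $G$ with exactly one end in~$S$. For distinct vertices $u,v$ we denote by $\lambda_G(u,v)$ the least size of a cut $\delta_G(S)$ that separates them. This is also the largest number of edge-disjoint $u$--$v$ paths. For every cardinal~$\kappa$, the relation `$u=v$ or $\lambda_G(u,v)\ge\kappa$' is an equivalence relation, whose classes are the \emph{$\kappa$-edge-blocks} of~$G$.

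For a set $F$ we put $\|F\|:=1$ if $F$ is finite and non-empty, and $\|F\|:=|F|$ otherwise. If $\varphi$ is the vertex map of a near-immersion of $H$ in~$G$, then
\begin{equation}\label{eq:necessary}
\|\delta_H(\varphi^{-1}(S))\|\le\|\delta_G(S)\|\qquad\text{for all }S\subset V(G).
\end{equation}
In particular, $\varphi$ decreases neither infinite degrees nor infinite values of~$\lambda$.

\begin{theorem}[Robertson and Seymour~\cite{RS}]\label{thm:RS}
Let $Q_0,Q_1,\ldots$ be finite multigraphs whose vertices are labelled from a well-quasi-order. Then there are $i<j$ and a weak immersion of $Q_i$ in $Q_j$ that maps every vertex to a vertex with a greater or equal label.
\end{theorem}

\subsection{Arrays}

Whenever we discuss arrays, the letters $X,Y,Z$ denote infinite subsets of~$\NN$, and $X^-:=X\setminus\{\min X\}$. An \emph{array} with \emph{base} $A$, where $A\subset\NN$ is infinite, is a map defined on the infinite subsets of $A$ that has a countable image and whose fibres are Borel in the product topology. We write $f\rest B$ for the restriction of an array $f$ to a smaller base~$B$.

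An array $f$ is \emph{bad} for a binary relation $R$ if there is no $X$ with $f(X)\mathrel R f(X^-)$. A quasi-order without bad arrays is a \emph{better-quasi-order}. Considering the arrays that depend only on $\min X$ shows that better-quasi-orders are well-quasi-orders.

\begin{theorem}[\cite{GP}, see also~\cite{Simpson}]\label{thm:GP}
Let $f$ be an array.
\begin{enumerate}
\item If the image of $f$ is finite, then some restriction of $f$ is constant.
\item Some restriction of $f$ is locally constant: its value at each $X$ is determined by a finite initial segment of~$X$.
\item If the values of $f$ are ordinals, then some restriction satisfies $f(X)\le f(X^-)$ for all~$X$.
\end{enumerate}
\end{theorem}

\noindent Here (iii) follows from~(i), because ordinals cannot decrease forever.

\section{Antichains of order \texorpdfstring{$\aleph_\omega$}{aleph omega}}\label{sec:anti}

\noindent Our graphs encode an ultrametric space in their edge-connectivity. The spaces are those of Stone~\cite{Stone}, which Pitz~\cite{Pitz} used to construct antichains for minors. Our use of Fodor's lemma follows Pitz.

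For every countable limit ordinal $\alpha$ fix a strictly increasing sequence $\eta_\alpha\colon\NN\to\alpha$ with supremum~$\alpha$. Given a non-empty set $S$ of such ordinals, we define a graph $G_S$ as follows. We start with the vertex set~$S$. For every finite sequence $u$, possibly empty, that is an initial segment of some $\eta_\alpha$ with $\alpha\in S$, we add a set $K_u$ of $\aleph_{|u|+1}$ new vertices and turn
\[
K_u\cup\{\alpha\in S: u\text{ is an initial segment of }\eta_\alpha\}
\]
into a clique. The graph $G_S$ is a connected union of infinite cliques, so it is infinitely edge-connected. It has order~$\aleph_\omega$.

\begin{keylemma}\label{key:stationary}
If $G_S\lesssim G_T$, then $S\setminus T$ is not stationary in~$\omega_1$.
\end{keylemma}

\begin{proof}[Proof of Theorem~\ref{main:antichain}]
The countable limit ordinals can be partitioned into $\aleph_1$ stationary sets~\cite[Chapter~8]{Jech}. By Key Lemma~\ref{key:stationary}, the corresponding graphs are as desired.
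\end{proof}

\subsection{Proof of Key Lemma~\ref{key:stationary}}

The vertices in $K_u$ have degree $\aleph_{|u|+1}$, so $S$ is the set of vertices of degree $\aleph_\omega$ in~$G_S$. For distinct $\alpha,\beta\in S$ let $\Delta(\alpha,\beta)$ be the length of the longest common initial segment of $\eta_\alpha$ and~$\eta_\beta$. We claim that
\[
\lambda_{G_S}(\alpha,\beta)=\aleph_{\Delta(\alpha,\beta)+1}.
\]
Put $n:=\Delta(\alpha,\beta)$. The two vertices lie in a common clique of size~$\aleph_{n+1}$, which gives the lower bound. For the upper bound, let $v$ be the initial segment of $\eta_\alpha$ of length $n+1$. Let $W$ consist of all $\gamma\in S$ such that $\eta_\gamma$ extends~$v$, together with all the sets $K_u$ such that $u$ equals or extends~$v$. Then $W$ contains $\alpha$ but not~$\beta$. Every edge leaving $W$ starts in $S$ and ends either in $S$ or in some $K_u$ with $|u|\le n$. There are at most $\aleph_{n+1}$ such edges, which proves the claim.

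A near-immersion of $G_S$ in $G_T$ therefore induces an injection $\varphi\colon S\to T$ that does not decrease~$\Delta$. So there is a map $\psi$ that sends, for all $\alpha\in S$ and $n\in\NN$, the first $n$ terms of $\eta_\alpha$ to the first $n$ terms of~$\eta_{\varphi(\alpha)}$. There is a club $C\subset\omega_1$ of ordinals $\gamma$ such that $\psi$ sends sequences with all terms below $\gamma$ to sequences with all terms below~$\gamma$.

Let $\gamma\in C\cap(S\setminus T)$. All terms of $\eta_{\varphi(\gamma)}$ lie below~$\gamma$, so $\varphi(\gamma)\le\gamma$. As $\gamma\notin T$, we have $\varphi(\gamma)<\gamma$. Since $\varphi$ is injective, Fodor's lemma implies that $C\cap(S\setminus T)$ is not stationary. Hence neither is $S\setminus T$.\qed

\subsection{A graph without non-trivial self-immersions}

As in~\cite{Oporowski,A08}, we obtain a rigid graph from incomparable pieces. We need as many pieces as each of them has edges.

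\begin{lemma}\label{lem:large}
There are $\aleph_\omega$ graphs of order $\aleph_\omega$ that are $2$-edge-connected, have only infinite degrees, and are pairwise incomparable under~$\le$.
\end{lemma}

\begin{proof}
Choose disjoint countably infinite subsets $\cA_1^0,\cA_2^0,\ldots$ of the antichain from Theorem~\ref{main:antichain}. For fixed $n$ and $m=1,\ldots,n$ we construct an antichain $\cA_n^m$ of $\aleph_m$ graphs of order $\aleph_\omega$ that are $(n-m+2)$-edge-connected and have only infinite degrees.

Put $k:=n-m+2$, so that the graphs in $\cA_n^{m-1}$ are $(k+1)$-edge-connected. For non-empty $I\subset\cA_n^{m-1}$ let $H_I$ be obtained from the disjoint union of the graphs in $I$ by adding a countably infinite clique, the \emph{centre}, and joining one vertex of each $A\in I$ to $k$ vertices of the centre. If $m>1$, we choose this vertex in the centre of~$A$. Then $H_I$ is $k$-edge-connected.

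Suppose that $H_I\le H_J$, and let $A\in I$. Since $A$ is uncountable and $(k+1)$-edge-connected, its vertices are mapped into a single graph $A'\in J$. No path between two vertices of $A'$ leaves~$A'$, so $A\le A'$ and hence $A=A'$. Thus $I\subset J$. A set of size $\aleph_{m-1}$ has $\aleph_m$ pairwise incomparable subsets, and these give us~$\cA_n^m$.

Every graph in $\cA_n^n$ contains a graph from~$\cA_n^0$. Moreover, each of its uncountable edge-blocks induces a copy of a graph in $\cA_n^0$ and has only one vertex with neighbours outside it. So if a graph in $\cA_n^n$ is weakly immersed in a graph in~$\cA_{n'}^{n'}$, then a graph in $\cA_n^0$ is weakly immersed in a graph in~$\cA_{n'}^0$, and $n=n'$. Hence $\bigcup_n\cA_n^n$ is the desired antichain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:rigid}]
A \emph{piece} is obtained from one of the graphs of Lemma~\ref{lem:large} by subdividing every edge once. We call the subdividing vertices \emph{small} and the others \emph{large}. We construct a graph $G$ in $\omega$ steps, starting with one piece. In each step, for every small vertex $w$ added in the previous step, we add a new piece and join $w$ by an edge $e_w$ to one of its large vertices. Reserving $\aleph_\omega$ pieces for each step, we can ensure that no piece is used twice. Then $G$ has order~$\aleph_\omega$, its small vertices have degree three, and its bridges are the edges~$e_w$.

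Let $\alpha$ be a weak immersion of $G$ in itself. Pieces are $2$-edge-connected, so $\alpha$ maps the vertices and edges of each piece into a single piece. It also maps large vertices to large vertices, so it induces a weak immersion between the corresponding unsubdivided graphs. Hence $\alpha$ maps every piece into itself. It follows that the path $\alpha(e_w)$ contains~$e_w$, for every small vertex~$w$.

If $\alpha(w)\ne w$, then $\alpha(e_w)$ uses two of the three edges at~$w$. If $\alpha(w)=w$, then all three edges at $w$ are used by paths that end in~$w$. So in either case $w$ is not an inner vertex of any path of $\alpha$ other than~$\alpha(e_w)$. Moreover, as all degrees are at least three, $w$ is not the image of any vertex other than~$w$.

Now let $uw$ be an edge of a piece, with $u$ large and $w$ small. The path $\alpha(uw)$ lies in that piece, starts at a large vertex and has no small inner vertex. So it is a single edge, and $\alpha(w)$ is small. This implies $\alpha(w)=w$. Hence $\alpha(u)$ is adjacent to every neighbour of $u$ in its piece. Two of these have only $u$ as a common neighbour, so $\alpha(u)=u$. Thus $\alpha$ fixes all vertices and all edges of the pieces, and therefore also the bridges.
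\end{proof}

\section{Well-quasi-ordering below \texorpdfstring{$\aleph_\omega$}{aleph omega}}\label{sec:wqo}

\noindent We will derive Theorem~\ref{main:wqo} from the following result.

\begin{theorem}\label{thm:bqo}\leavevmode
\begin{enumerate}
\item The graphs of order less than $\aleph_\omega$ are better-quasi-ordered by~$\lesssim$.
\item The infinitely edge-connected graphs that have order less than $\aleph_\omega$ or have a normal spanning tree are better-quasi-ordered by~$\le$.
\end{enumerate}
\end{theorem}

\noindent By a theorem of Halin~\cite{Halin}, every connected graph without a subdivided infinite clique has a normal spanning tree. So (ii) covers all infinitely edge-connected planar graphs.

\subsection{Overview of the proof of Theorem 1}

We first show that the necessary condition~\eqref{eq:necessary} is also sufficient, for graphs of any cardinality (Key Lemma~\ref{key:cut}). It yields a near-immersion in general, and a weak immersion if the host graph is infinitely edge-connected. So only the sizes of cuts matter.

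We then show that each graph in Theorem~\ref{thm:bqo} has the same cut sizes as some tree whose edges are weighted by cardinals (Key Lemma~\ref{key:tree}). This is the only step that needs the bound~$\aleph_\omega$.

Finally, we prove that weighted trees are better-quasi-ordered by embeddings that send each edge to a path of edges at least as heavy (Key Lemma~\ref{key:gap}).

\subsection{The cut condition}

\begin{keylemma}\label{key:cut}
Let $D$ and $G$ be multigraphs on the same vertex set $V$ such that
\begin{enumerate}[label={\normalfont (C\arabic*)}]
\item $\|\delta_D(S)\|\le\|\delta_G(S)\|$ for all $S\subset V$.
\end{enumerate}
Then the identity on $V$ extends to a near-immersion of $D$ in~$G$. It extends to a weak immersion if in addition
\begin{enumerate}[label={\normalfont (C\arabic*)},start=2]
\item $\delta_D(S)$ is empty whenever $\delta_G(S)$ is finite.
\end{enumerate}
\end{keylemma}

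\begin{corollary}\label{cor:cut}
Let $G$ be an infinitely edge-connected graph and $H$ any multigraph. An injection $\varphi\colon V(H)\to V(G)$ extends to a weak immersion if and only if $|\delta_H(\varphi^{-1}(S))|\le|\delta_G(S)|$ for all $S\subset V(G)$. In particular, $H\lesssim G$ implies $H\le G$.\qed
\end{corollary}

We reduce Key Lemma~\ref{key:cut} to the countable case by the method that Soukup~\cite{Soukup} used for Laviolette's bond-faithful decompositions~\cite{Laviolette}. By a \emph{model} we mean an elementary submodel $M$ of $H(\chi)$ with $|M|\subset M$, where $\chi$ is a sufficiently large regular cardinal. A set in $M$ of size at most $|M|$ is a subset of~$M$, and a larger set in $M$ has $|M|$ elements in~$M$. We write $G\cap M$ and $G\setminus M$ for the multigraphs on $V$ with edge sets $E(G)\cap M$ and $E(G)\setminus M$.

\begin{lemma}\label{lem:model}
Suppose that $(D,G)$ satisfies {\rm(C1)}, and let $M$ be a model with $D,G\in M$. Put $\mu:=|M|$ and $L:=(D\setminus M)\cup(G\setminus M)$.
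\begin{enumerate}
\item Any two vertices $u,v\in M$ in the same component of $L$ satisfy $\lambda_G(u,v)>\mu$.
\item Both $(D\cap M,G\cap M)$ and $(D\setminus M,G\setminus M)$ satisfy {\rm(C1)}. They satisfy {\rm(C2)} if $(D,G)$ does.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\lambda_G(u,v)\le\mu$, then $M$ contains a set $S$ separating $u$ from $v$ with $|\delta_G(S)|\le\mu$. By~(C1), also $|\delta_D(S)|\le\mu$. So both cuts are subsets of~$M$, and no edge of $L$ leaves~$S$.

(ii) Let $(D',G')$ be one of the two pairs, and let $S\subset V$. Suppose first that $|\delta_{G'}(S)|\ge\mu$. For the first pair, $D'$ has at most $\mu$ edges. For the second pair, $|\delta_{G'}(S)|=|\delta_G(S)|\ge|\delta_{D'}(S)|$. So both conditions hold for~$S$.

Now suppose that $|\delta_{G'}(S)|<\mu$. Any two vertices $u,v\in M$ with $\lambda_G(u,v)>\mu$ are joined by $\mu$ edge-disjoint paths in $G\cap M$, and also in $G\setminus M$. So $S$ does not separate them. Let $S'$ be the union of the vertex sets of those components of $L$ that meet $S\cap M$. By~(i) we have $S'\cap M=S\cap M$. No edge of $L$ leaves~$S'$, and every edge in $M$ has both ends in~$M$. Hence
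\[
\delta_G(S')=\delta_{G\cap M}(S)\qquad\text{and}\qquad\delta_G(S\mathbin{\triangle}S')=\delta_{G\setminus M}(S),
\]
and the same equations hold for~$D$. So the conditions for $(D',G')$ and $S$ are those for $(D,G)$ and one of the sets $S'$ and $S\mathbin{\triangle}S'$.
\end{proof}

\begin{proof}[Proof of Key Lemma~\ref{key:cut}]
We use induction on $\kappa:=|E(D)|+|E(G)|$.

Suppose that $\kappa$ is countable, and list the edges of $D$ as $d_1,d_2,\ldots$ and those of $G$ as $e_1,e_2,\ldots$. If (C2) holds, then the ends of each $d_i$ cannot be separated by finitely many edges of~$G$, and we choose edge-disjoint paths greedily.

If only (C1) is assumed, let $G_n$ be obtained from $G$ by deleting all $e_k$ with $k\le n$. By~(C1), the ends of each $d_i$ lie in one component of $G_0=G$. Choose $n(i)\le i$ maximal such that they lie in one component of~$G_{n(i)}$, and join them by a path in~$G_{n(i)}$. For fixed~$n$, all components of $G_n$ define finite cuts of~$G$, and all but finitely many of these cuts are empty. So by~(C1), only finitely many $d_i$ join distinct components of~$G_n$. Hence $n(i)\ge n$ for all but finitely many~$i$, and $e_n$ lies on only finitely many of the paths.

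Suppose now that $\kappa$ is uncountable. Choose a continuous increasing chain $(M_\alpha)_{\alpha<\kappa}$ of models containing $D$ and~$G$, with $|M_\alpha|=|\alpha|+\aleph_0$ and $\alpha\subset M_\alpha\in M_{\alpha+1}$. Its union contains all edges of $D$ and~$G$. So these edges are partitioned by $(D\cap M_0,G\cap M_0)$ and the pairs
\[
\bigl((D\setminus M_\alpha)\cap M_{\alpha+1},\ (G\setminus M_\alpha)\cap M_{\alpha+1}\bigr).
\]
Each of these pairs has fewer than $\kappa$ edges, and it inherits the hypotheses by at most two applications of Lemma~\ref{lem:model}. We apply the induction hypothesis to each pair and combine the paths.
\end{proof}

\subsection{Representing graphs by weighted trees}

A \emph{weighted tree} is a tree $T$ with a cardinal $w(e)$ for every edge~$e$. Let $T^w$ be the multigraph obtained by replacing each edge $e$ with $w(e)$ parallel edges. We say that $(T,w)$ \emph{represents} a multigraph $G$ if $V(T)=V(G)$ and $\|\delta_{T^w}(S)\|=\|\delta_G(S)\|$ for all~$S$. In this case Key Lemma~\ref{key:cut} gives $G\lesssim T^w\lesssim G$.

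\begin{keylemma}\label{key:tree}
Every graph of order less than~$\aleph_\omega$, and every infinitely edge-connected graph with a normal spanning tree, is represented by a weighted tree.
\end{keylemma}

We begin with a known fact, compare~\cite[Section~5]{Kurkofka}, whose countable case has a short proof.

\begin{lemma}\label{lem:finsep}
Let $G$ be a countable connected multigraph in which any two vertices are separated by a finite cut. Then $G$ has a spanning tree whose fundamental cuts are finite.
\end{lemma}

\begin{proof}
We grow a finite subtree, together with a partition of $V(G)$ into connected sets $P_v\ni v$ with $\delta_G(P_v)$ finite, one for each vertex $v$ of the subtree. We start with a single vertex.

To add a given vertex $x\in P_v\setminus\{v\}$, take a path $vu\ldots x$ in~$G[P_v]$. Intersecting $P_v$ with finitely many sides of finite cuts and passing to a component, we find a connected set $S\subset P_v$ with $\delta_G(S)$ finite that contains $v$ but no other vertex of the path. Let $P_u$ be the vertex set of the component of $G[P_v\setminus S]$ containing~$u$. Then $P_u$ and $P_v\setminus P_u$ are connected and define finite cuts. We add the edge $vu$ to the tree, replace $P_v$ with $P_v\setminus P_u$, and continue along the path until we reach~$x$.

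Adding all vertices in turn yields a spanning tree. The fundamental cut of $vu$ is $\delta_G(P_u)$, for the set $P_u$ as first defined.
\end{proof}

\begin{lemma}\label{lem:small}
For every $n\in\NN$, every connected multigraph $G$ with at most $\aleph_n$ edges is represented by a weighted tree.
\end{lemma}

\begin{proof}
We use induction on~$n$. Put $\kappa:=\aleph_n$. Let $G'$ be obtained from $G$ by identifying the vertices in each $\kappa$-edge-block and deleting loops. A cut of size less than $\kappa$ splits no $\kappa$-edge-block, so any two vertices of $G'$ are separated by fewer than $\kappa$ edges.

It suffices to represent~$G'$. Indeed, given a weighted tree for~$G'$, replace each vertex with an arbitrary tree on the corresponding $\kappa$-edge-block, with all weights~$\kappa$, and attach the old edges to arbitrary vertices of their $\kappa$-edge-blocks. If a set $S$ splits a $\kappa$-edge-block, then its cut has size $\kappa$ both in $G$ and in the new weighted tree. Otherwise the two cuts come from $G'$ and the tree representing it.

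If $n=0$, take a spanning tree $T$ of $G'$ from Lemma~\ref{lem:finsep}, with all weights~$1$. Every cut $\delta_{G'}(S)$ includes $\delta_T(S)$ and is covered by the fundamental cuts of the edges in~$\delta_T(S)$. So $T$ represents~$G'$.

If $n>0$, put $\mu:=\aleph_{n-1}$. We may assume that $G'$ has an edge. We claim that every block $B$ of $G'$ has at most $\mu$ edges. Take a model $M$ of size $\mu$ with $B\in M$. It contains an edge of~$B$. If some other edge of $B$ lies outside~$M$, then a cycle through these two edges contains a path in $B\setminus M$ between two distinct vertices in~$M$. This contradicts Lemma~\ref{lem:model}\,(i), applied to $B$ and an edgeless~$D$.

By the induction hypothesis, every block of $G'$ is represented by a weighted tree. The union of these trees is a tree on~$V(G')$. It represents~$G'$, because the value of $\|\cdot\|$ on a disjoint union is determined by its values on the parts.
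\end{proof}

\begin{lemma}\label{lem:nst}
Every infinitely edge-connected graph $G$ with a normal spanning tree is represented by a weighted tree.
\end{lemma}

\begin{proof}
The words `above', `below', `child' and `height' refer to the normal spanning tree, and $\lambda:=\lambda_G$. Let $U_v$ consist of $v$ and all vertices above it. If $v$ is not the root, then the neighbourhood $N(U_v)$ is a finite non-empty set of vertices below~$v$. Choose $p(v)\in N(U_v)$ with $\lambda(v,p(v))$ maximum. The edges $vp(v)$ form a tree $T$ on~$V(G)$, and we put $w(vp(v)):=\lambda(v,p(v))$. We make two claims.

\emph{Every edge on the $x$--$y$ path in $T$ has weight at least $\lambda(x,y)$.} We use induction on the sum of the heights of $x$ and~$y$, and may assume that $y\notin U_x$. Every $x$--$y$ path in $G$ meets the finite set $N(U_x)$, so $w(xp(x))\ge\lambda(x,y)$. Hence either $p(x)=y$, or $\lambda(p(x),y)\ge\lambda(x,y)$ and we apply the induction hypothesis to $p(x)$ and~$y$.

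\emph{For every edge $e=vp(v)$ of~$T$, at most $w(e)$ edges of $G$ join the two components of $T-e$.} Suppose not, and put $\kappa:=w(e)^+$. Every vertex is the upper end of only finitely many edges, so these edges have at least $\kappa$ upper ends. As $\kappa$ is regular and uncountable, some vertex $z$ has $\kappa$ children $c$ such that $U_c$ contains the upper end of one of these edges, $a_cb_c$ say. We may assume that no such $U_c$ contains~$v$. Apply $p$ repeatedly to each of $a_c$ and $b_c$ for as long as it lies in~$U_c$. The resulting vertices $x_c,y_c$ lie in~$N(U_c)$. As we did not traverse~$e$, they lie in distinct components of $T-e$. Only finitely many vertices lie at or below~$z$, so $\kappa$ children $c$ yield the same pair $x,y$. Then $\lambda(x,y)\ge\kappa$, contrary to the first claim.

Now let $\emptyset\ne S\subsetneq V(G)$. The second claim gives $|\delta_G(S)|\le|\delta_{T^w}(S)|$. Conversely, put $\mu:=|\delta_G(S)|$, and let $vp(v)\in\delta_T(S)$. This edge has weight at most~$\mu$. The connected set $U_v\cup\{p(v)\}$ spans an edge of~$\delta_G(S)$, so $v$ lies at or below an end of such an edge. As $\mu$ is infinite, there are at most $\mu$ such vertices~$v$. Hence $|\delta_{T^w}(S)|\le\mu$.
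\end{proof}

\begin{proof}[Proof of Key Lemma~\ref{key:tree}]
Lemmas~\ref{lem:small} and~\ref{lem:nst} cover the connected graphs. For a disconnected graph, we join trees representing its components by edges of weight~$0$.
\end{proof}

\subsection{Embedding weighted trees}

A \emph{gap embedding} of a weighted tree $(T,w)$ in another, $(T',w')$, is an embedding of a subdivision of $T$ in $T'$ in which the path replacing an edge $e$ consists of edges of weight at least~$w(e)$. It clearly yields a weak immersion between the two associated multigraphs.

\begin{keylemma}\label{key:gap}
The weighted trees are better-quasi-ordered by gap embedding.
\end{keylemma}

Without weights, this is Nash-Williams' tree theorem~\cite{NW65}. K\v r\'i\v z proved the gap theorem for finite trees in~\cite{Kriz89} and treated infinite trees in~\cite{Kriz95}, and we make no claim to the statement. We give a full proof of the form that we need. It rests on the following version of the minimal bad array argument.

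Let $P$ be a rayless rooted forest, let $r$ assign an ordinal \emph{weight} to each of its nodes, and let $R$ be any binary relation on~$P$. Every node counts as a descendant of itself. If $b$ is a descendant of~$a$, then $m(a,b)$ denotes the least weight of a node on the path from $a$ to~$b$.

\begin{keylemma}\label{key:array}
Suppose that the following two conditions hold.
\begin{enumerate}[label={\normalfont (G\arabic*)}]
\item If $b$ is a descendant of~$a$, and if $p\mathrel R b$ and $r(p)\le m(a,b)$, then $p\mathrel R a$.
\item For every bad array $f$ into $P$ there is a bad array~$g$, whose base is included in that of~$f$, such that $g(X)$ is always a child of~$f(X)$.
\end{enumerate}
Then there is no bad array into~$P$.
\end{keylemma}

\begin{proof}[Proof of Key Lemma~\ref{key:gap}]
Suppose that there is a bad array of weighted trees. We take its countably many values to be disjoint, root each of them, and add a new \emph{root edge} of weight $0$ below each root. For each edge $e$ of these trees, we list the edges directly above $e$ as $(e_\xi)_{\xi<\beta_e}$. Given a relation $Q$ on the edges, we say that a sequence of edges \emph{$Q$-embeds} in another if some strictly increasing map between their index sets takes every term to a term to which it is $Q$-related.

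We define relations $R_\gamma$ by recursion on the ordinal~$\gamma$. Let $e\mathrel{R_\gamma}e'$ if $w(e)\le w(e')$ and for every $\gamma'<\gamma$ there is an edge $e''$, equal to or above~$e'$, such that
\begin{itemize}
\item all edges on the path from $e'$ to $e''$ inclusive have weight at least $w(e)$, and
\item $(e_\xi)_{\xi<\beta_e}$ $R_{\gamma'}$-embeds in $(e''_\xi)_{\xi<\beta_{e''}}$.
\end{itemize}
These relations decrease with~$\gamma$, so $R_{\gamma_0}=R_{\gamma_0+1}$ for some~$\gamma_0$. If $e\mathrel{R_{\gamma_0}}e'$, then we can map $e$ to the path from $e'$ to~$e''$ and continue in the same way with the edges~$e_\xi$, level by level. So if two root edges are $R_{\gamma_0}$-related, then there is a gap embedding between their trees.

A \emph{position} is either a pair $(e,\gamma)$ or a triple $(e,\beta,\gamma)$, where $\gamma\le\gamma_0$ and $\beta\le\beta_e$. The pair has weight~$w(e)$. All triples have the same weight, an ordinal greater than every~$w(e)$. From $(e,\gamma)$ we may \emph{move} to $(e,\beta_e,\gamma')$ for any $\gamma'<\gamma$. From $(e,\beta,\gamma)$ we may move to $(e,\xi,\gamma)$ or to $(e_\xi,\gamma)$ for any $\xi<\beta$. There is no infinite sequence of moves. We define $R$ by
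\begin{align*}
(e,\gamma)&\mathrel R(e',\gamma')&&\text{if }e\mathrel{R_\gamma}e',\\
(e,\gamma)&\mathrel R(e',\beta',\gamma')&&\text{if }e\mathrel{R_\gamma}e'_\xi\text{ for some }\xi<\beta',\\
(e,\beta,\gamma)&\mathrel R(e',\beta',\gamma')&&\text{if }(e_\xi)_{\xi<\beta}\ R_\gamma\text{-embeds in }(e'_\xi)_{\xi<\beta'}.
\end{align*}
Let $P$ be the forest of non-empty finite sequences of positions linked by moves. Each sequence inherits its weight and its $R$-relations from its last term, with which we identify it. Sending $X$ to the pair formed by the root edge of its tree and $\gamma_0$ gives a bad array into~$P$. So it remains to verify (G1) and~(G2).

For (G1) we may assume that $b$ is a child of~$a$. If $p$ is a triple, then so are $a$ and~$b$, by their weights. If $a$ is a triple, then $b$ stands for an initial segment or a term of its sequence, and $p\mathrel R a$ follows. In the remaining case, $p=(e,\gamma)$ and $a=(e',\gamma')$, where $w(e)\le w(e')$ and $e\mathrel{R_\gamma}e'_\xi$ for some~$\xi$. Then $e\mathrel{R_\gamma}e'$, as required.

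For (G2), let $f$ be bad. By Theorem~\ref{thm:GP} we may assume that its values are all pairs or all triples, and that $r(f(X))\le r(f(X^-))$ for all~$X$. The choices below depend only on $f(X)$ and $f(X^-)$, so they define arrays.

Suppose that $f(X)=(e,\gamma)$ and that $e'$ is the edge of $f(X^-)$. Since $w(e)\le w(e')$, there is a least $\gamma'<\gamma$ such that $(e_\xi)_{\xi<\beta_e}$ does not $R_{\gamma'}$-embed in $(e'_\xi)_{\xi<\beta_{e'}}$. Then $g(X):=(e,\beta_e,\gamma')$ defines a bad array.

Suppose that $f(X)=(e,\beta,\gamma)$. Try to $R_\gamma$-embed its sequence in that of $f(X^-)$, always using the least index available. This fails at some index $\xi<\beta$. As the greedy choice is pointwise least, the first $\xi+1$ terms do not $R_\gamma$-embed at all. Put $g_1(X):=(e,\xi,\gamma)$ and $g_2(X):=(e_\xi,\gamma)$. We cannot have both $g_1(X)\mathrel R g_1(X^-)$ and $g_2(X)\mathrel R g_2(X^-)$, since together these would embed the first $\xi+1$ terms. By Theorem~\ref{thm:GP}\,(i), a restriction of $g_1$ or of $g_2$ is bad.
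\end{proof}

\subsection{Proof of Key Lemma~\ref{key:array}}

A minimal bad array argument lowers some values of an array while keeping others. By~(G1), this preserves badness as long as the lowered values pass no node that is too light. We will find finite initial segments of the base that can be kept without this danger.

A \emph{descent} is a sequence $(f_\tau)_{\tau\le\theta}$ of arrays into $P$ with a common base, where $\theta$ is a countable ordinal, with the following properties. Each $f_{\tau+1}(X)$ is either $f_\tau(X)$ or a child of it. At a limit~$\tau$, the node $f_\tau(X)$ is the eventual value of $f_\sigma(X)$ for $\sigma<\tau$, which exists as $P$ is rayless. We write $g\reach f$ if some descent consisting of bad arrays leads from a restriction of $f$ to~$g$. In this case we put $m_{f,g}(X):=m(f(X),g(X))$.

The relation $\reach$ is transitive. If $f_{i+1}\reach f_i$ for all $i\in\NN$ and an infinite set $B$ is included in all their bases, then the eventual values form a bad array $f_\infty$ with base~$B$, and $f_\infty\reach f_i$ for all~$i$. We call $f_\infty$ the \emph{limit} on~$B$.

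\begin{lemma}\label{lem:splice}
Let $f$ be a bad array with base~$A$, and let $g\reach f$ have base~$B$. Suppose that $r(f(X))\le m_{f,g}(X^-)$ for all $X\subset A$ with $X\not\subset B$ and $X^-\subset B$. Then the array $f'$ with base $A$ that agrees with $g$ on the subsets of $B$ and with $f$ elsewhere satisfies $f'\reach f$.
\end{lemma}

\begin{proof}
Extend each array of the descent from $f\rest B$ to $g$ by the values of~$f$. The extended arrays are bad by~(G1).
\end{proof}

\begin{lemma}\label{lem:stop}
Let $(f_\tau)_{\tau\le\theta}$ be a descent and $d$ an array of ordinals with the same base. Suppose that for every $X$ there is a least $\tau(X)$ with $r(f_{\tau(X)}(X))<d(X)$, and that $f_\tau(X)\mathrel R f_\tau(X^-)$ fails for all $\tau\le\tau(X)$. Then there is an array $g\reach f_0$ with $r(g(X))<d(X)$ for all~$X$.
\end{lemma}

\begin{proof}
Put $g(X):=f_{\tau(X)}(X)$. By Theorem~\ref{thm:GP}\,(iii), we may restrict the base so that none of $d(X)$, $\tau(X)$ and $r(g(X))$ decreases from $X$ to~$X^-$. The arrays $g_\tau(X):=f_{\min\{\tau,\tau(X)\}}(X)$ form a descent ending in~$g$, and we claim that they are bad.

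For $\tau\le\tau(X)$, the nodes $g_\tau(X)$ and $g_\tau(X^-)$ are unrelated by assumption. For $\tau>\tau(X)$, consider the path from $f_{\tau(X)}(X^-)$ to $g_\tau(X^-)$. Each of its nodes either has weight at least $d(X^-)$ or equals~$g(X^-)$, so it has weight at least $r(g(X))$. By~(G1), $g(X)\mathrel R g_\tau(X^-)$ would imply $f_{\tau(X)}(X)\mathrel R f_{\tau(X)}(X^-)$, which is false.
\end{proof}

From now on we denote unions by juxtaposition and omit the braces of singletons, so that $xtZ$ means $\{x\}\cup t\cup Z$. A \emph{condition} is a pair $(s,f)$ of a bad array $f$ and a finite initial segment $s$ of its base. The rest of the base is its \emph{tail}. For $x\in s$, the \emph{demand} of $x$ in $f$ is the array $Y\mapsto r(f(xY))$.

The next two definitions are made together, by recursion on the size of the finite set.
\begin{itemize}
\item Let $f$ be a bad array, $t$ a finite subset of its base, and $d$ an array of ordinals defined on that base. A \emph{$d$-leak of $f$ at $t$} is a safe condition $(t,h)$ with $h\reach f$ such that $m_{f,h}(tZ)<d(tZ)$ for all subsets $Z$ of its tail. If there is none, then $t$ is \emph{$d$-tight} in~$f$.
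\item A condition $(s,f)$ is \emph{safe} if for every $x\in s$ and every set $t\subset s$ of elements greater than~$x$, possibly empty, $t$ is tight in $f$ for the demand of~$x$.
\end{itemize}
The recursion is sound because $|t|<|s|$ in the second definition. Every condition $(\emptyset,f)$ is safe. We will use the following three facts.
\begin{enumerate}[label=(S\arabic*)]
\item If $t$ is $d$-tight in~$f$, then it is $d$-tight in every $g\reach f$ whose base includes~$t$. Indeed, leaks of $g$ are leaks of~$f$.
\item If $(s,f)$ is safe, $t\subset s$, and $A$ is an infinite subset of the tail, then $(t,f\rest tA)$ is safe. This follows from~(S1). In particular, a leak remains a leak when we thin out its tail.
\item If $t$ is $d$-tight in $f$ and $(t,h)$ is safe with $h\reach f$, then we can thin out the tail of $(t,h)$ so that $m_{f,h}(tZ)\ge d(tZ)$ for all subsets $Z$ of the tail. This follows from Theorem~\ref{thm:GP}\,(i) and~(S2).
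\end{enumerate}

\begin{lemma}\label{lem:merge}
Let $(s,f)$ and $(t,h)$ be safe conditions with $t\subset s$ and $h\reach f$. Then there is a safe condition $(s,f')$ with $f'\reach f$, whose tail $A$ is included in that of $(t,h)$, such that $f'$ agrees with $h$ on the subsets of $tA$ and with $f$ elsewhere.
\end{lemma}

\begin{proof}
By (S2) and~(S3), we can thin out the tail of $(t,h)$ to a set $A$ above $s$ such that $m_{f,h}(uZ)\ge r(f(xuZ))$ for all $x\in s\setminus t$, all $u\subset t$ above $x$ and all $Z\subset A$. Lemma~\ref{lem:splice}, applied to $f\rest sA$ and $h\rest tA$, gives~$f'$.

To see that $(s,f')$ is safe, let $x\in s$ and let $u\subset s$ lie above~$x$. Suppose that $f'$ has a leak at $u$ for the demand of~$x$. We may assume that its tail lies in~$A$. If $xu\subset t$, then it is a leak of $h$ for the demand of $x$ in~$h$. Otherwise it is a leak of $f$ for the demand of $x$ in~$f$. Both are impossible.
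\end{proof}

The main step is to show that safe conditions can be extended.

\begin{lemma}\label{lem:extend}
Let $(s,f)$ be a safe condition.
\begin{enumerate}[label={\normalfont (\Alph*)}]
\item If $s$ is $d$-tight in~$f$, then there is a safe condition $(s,f')$ with $f'\reach f$ such that $sy$ is $d$-tight in $f'$ for every $y$ in its tail.
\item There is a safe condition $(sy,f')$ with $f'\reach f$, for some $y$ in the tail of $(s,f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove both statements together by induction on~$|s|$.

\smallskip
\emph{Statement {\rm(A)} for $s=\emptyset$.} Suppose that it fails. Then we find $y_1<y_2<\cdots$ and conditions $(y_i,h_i)$ such that $(y_1,h_1)$ is a $d$-leak of~$f$, and $(y_{i+1},h_{i+1})$ is a $d$-leak of the restriction of $h_i$ to its tail. We concatenate the corresponding descents to a descent with base $\{y_1,y_2,\ldots\}$, in which a set $X$ with least element $y_i$ follows the first $i$ descents and then keeps its value. During these $i$ descents the values at $X$ and $X^-$ are unrelated, and at some point the weight at $X$ is less than~$d(X)$. So Lemma~\ref{lem:stop} yields a $d$-leak of $f$ at~$\emptyset$, a contradiction.

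\smallskip
\emph{Statement {\rm(B)} for $s=\emptyset$.} Suppose that it fails, and put $f_0:=f$. Given $f_i\reach f$, let $y_i$ be the least element of its base. As $(y_i,f_i)$ is not safe, $f_i$ has a leak at $\emptyset$ for the demand of~$y_i$. By Lemma~\ref{lem:stop} there is an array $f_{i+1}\reach f_i$, with base above~$y_i$, such that $r(f_{i+1}(Z))<r(f_i(y_iZ))$ for all~$Z$. But then the ordinals $r(f_i(\{y_i,y_{i+1},\ldots\}))$ decrease forever.

\smallskip
\emph{Statement {\rm(A)} for $s\ne\emptyset$.} Suppose that it fails. Put $f_0:=f$, and let $A_0$ be the tail of $(s,f)$. We construct $y_1<y_2<\cdots$ and arrays $f_i\reach f_{i-1}$ with bases $sy_1\ldots y_iA_i$, where $A_i$ lies above $y_i$ and $y_iA_i\subset A_{i-1}$, such that
\begin{enumerate}[label=(\alph*)]
\item $(sy_i,f_i\rest sy_iA_i)$ is safe;
\item $m_{f,f_i}(sy_iZ)<d(sy_iZ)$ for all $Z\subset A_i$;
\item $f_i$ agrees with $f_{i-1}$ on all sets that contain some $y_j$ with $j<i$.
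\end{enumerate}

Suppose that $f_{i-1}$ is given. For $1\le j<i$, let $d_j$ be the demand of $y_j$ in~$f_j$. By (a) and~(S1), the empty set is $d_j$-tight in $f_{i-1}\rest A_{i-1}$. Applying (A) for the empty set once for each~$j$, we find an array $g\reach f_{i-1}\rest A_{i-1}$ in which every singleton is $d_j$-tight for all $j<i$. By~(S3) we may assume that $m_{f_{i-1},g}\ge d_j$ everywhere, for all $j<i$.

The condition $(s,f_{i-1}\rest sA_{i-1})$ is safe. We combine it with $(\emptyset,g)$ by Lemma~\ref{lem:merge}, and obtain a safe condition $(s,g')$. As (A) fails, $g'$ has a $d$-leak $(sy_i,h)$ for some $y_i$ in its tail. Both $\{y_i\}$ and $\emptyset$ are $d_j$-tight in~$g$. So by (S2) and~(S3), we can thin out the tail of $(sy_i,h)$ to a set $A_i$ such that $m_{g,h}(Z)\ge d_j(Z)$ for all $Z\subset y_iA_i$ and all $j<i$. For these $Z$ and $j$ it follows, using~(c), that
\[
m_{f_{i-1},h}(Z)\ge d_j(Z)=r(f_{i-1}(y_jZ)).
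\]
So Lemma~\ref{lem:splice} applies to $f_{i-1}\rest sy_1\ldots y_iA_i$ and~$h$. It gives an array $f_i$ satisfying (a)--(c).

Let $f_\infty$ be the limit on $s\cup\{y_1,y_2,\ldots\}$. By~(c), it agrees with $f_i$ on all sets containing~$y_i$. We claim that $(s,f_\infty)$ is safe. If not, then for some $x\in s$ and some $t\subset s$ above $x$ there is a leak $(t,k)$ of $f_\infty$ for the demand of~$x$. We may assume that its tail lies above~$s$. As $|t|<|s|$, we can apply (B) to $(t,k)$, and obtain a safe condition $(ty_i,k')$ with $k'\reach k$ for some~$i$. All subsets $Z$ of its tail satisfy
\[
m_{f_i,k'}(ty_iZ)\le m_{f_\infty,k}(ty_iZ)<r(f_\infty(xty_iZ))=r(f_i(xty_iZ)).
\]
This contradicts~(a), so $(s,f_\infty)$ is safe. By~(b) it is a $d$-leak of $f$ at~$s$, a contradiction.

\smallskip
\emph{Statement {\rm(B)} for $s\ne\emptyset$.} Consider the pairs $(x,t)$ with $x\in s$ and $t\subset s$ above~$x$, in order of decreasing~$|t|$. For each pair in turn, restrict the current array to $t$ and the tail, apply (A) to $t$ and the current demand of~$x$, and combine the result with the current condition by Lemma~\ref{lem:merge}. Afterwards $ty$ is tight for the demand of~$x$, for every $y$ in the tail.

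The step for a pair $(x',t')$ changes values only on sets that meet $s$ in a subset of~$t'$. So neither the step for $(x,t)$ nor any later step changes the values on sets including~$xt$, and the tightness just obtained persists by~(S1). We end with a safe condition $(s,g)$ with $g\reach f$ in which, for every pair $(x,t)$ and every $y$ in the tail, both $t$ and $ty$ are tight for the demand of~$x$.

By (B) for the empty set, applied to the restriction of $g$ to the tail, there is a safe condition $(y,h)$ with $h\reach g$ and $y$ above~$s$. By (S2) and~(S3), applied to $\{y\}$ and to~$\emptyset$, we may assume that $m_{g,h}(Z)\ge r(g(xZ))$ for all $x\in s$ and all subsets $Z$ of the base $B$ of~$h$. Let $f'$ be the array that Lemma~\ref{lem:splice} gives for $g\rest sB$ and~$h$. The demands of the elements of $s$ have not changed, so their requirements hold in $f'$ by~(S1). The only requirement for $y$ holds because $(y,h)$ is safe. Hence $(sy,f')$ is safe.
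\end{proof}

\begin{proof}[Proof of Key Lemma~\ref{key:array}]
Suppose that there is a bad array into~$P$. As $P$ is rayless, we can assign to every node $p$ an ordinal $o(p)$ that is greater than the ordinals assigned to its children. For a condition $(s,f)$ and $t\subset s$, let $\rho(t,f)$ be the supremum of $o(f(tZ))$ over the subsets $Z$ of the tail. This does not increase when we pass to a condition $(s,f')$ with $f'\reach f$.

By Lemma~\ref{lem:extend}\,(B) there are safe conditions $(s_n,f_n)$ with $|s_n|=n$ and $f_{n+1}\reach f_n$, where $s_n$ is an initial segment of~$s_{n+1}$. Since $s_n$ has only finitely many subsets, we may choose each of them \emph{minimal}, in that no safe condition $(s_n,f')$ with $f'\reach f_n$ has $\rho(t,f')<\rho(t,f_n)$ for any $t\subset s_n$.

Let $f_\infty$ be the limit on $\bigcup_ns_n$. Apply (G2) to $f_\infty$ to obtain an array $g\reach f_\infty$. By Theorem~\ref{thm:GP}\,(ii) we may assume that $g$ is locally constant. Starting from $(\emptyset,g)$, repeated application of Lemma~\ref{lem:extend}\,(B) produces safe conditions whose finite sets are the initial segments of an infinite subset of the base of~$g$. So for one of them, $(t,h)$ say, $t$ is non-empty and $g(tZ)$ is the same node $p$ for all subsets $Z$ of the tail.

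Choose $n$ with $\max s_n=\max t$. Then $t\subset s_n$, and the tail of $(t,h)$ lies in that of $(s_n,f_n)$. Every subset $Z$ of the former satisfies
\[
o(h(tZ))\le o(p)<o(f_\infty(tZ))\le\rho(t,f_n).
\]
As $h\reach f_n$, Lemma~\ref{lem:merge} gives a safe condition $(s_n,f')$ with $f'\reach f_n$ and $\rho(t,f')\le o(p)<\rho(t,f_n)$. This contradicts the minimality of $(s_n,f_n)$.
\end{proof}

\subsection{From trees back to graphs}

\begin{proof}[Proof of Theorem~\ref{thm:bqo}]
Consider an array of graphs from one of the two classes. By Key Lemma~\ref{key:tree} we can choose a representing weighted tree for each of its values. By Key Lemma~\ref{key:gap} there is a set $X$ such that the tree $(T,w)$ representing the graph $H$ at $X$ has a gap embedding in the tree $(T',w')$ representing the graph $G$ at~$X^-$. Then
\[
H\lesssim T^w\le (T')^{w'}\lesssim G.
\]
This proves~(i). If $G$ is infinitely edge-connected, then $H\le G$ by Corollary~\ref{cor:cut}, which proves~(ii).
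\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:wqo}]
Theorem~\ref{thm:bqo} implies~(i), and also (ii) for infinitely edge-connected graphs. Now suppose only that each $G_n$ has finitely many edge-blocks. Then only finitely many edges of $G_n$ join distinct edge-blocks. So every edge-block induces either a single vertex or an infinitely edge-connected graph, and these induced graphs are well-quasi-ordered by~$\le$.

Let $Q_n$ be the finite multigraph obtained from $G_n$ by contracting each edge-block to a vertex, labelled with the graph that it induces. Theorem~\ref{thm:RS} gives $i<j$ and a weak immersion $\alpha$ of $Q_i$ in $Q_j$ such that $G_i[B]\le G_j[\alpha(B)]$ for every edge-block $B$ of~$G_i$. The vertex maps of these weak immersions combine to an injection $\varphi\colon V(G_i)\to V(G_j)$.

If an edge $uv$ of $G_i$ joins distinct edge-blocks, then $\alpha(uv)$ is a sequence of edges of~$G_j$. To extend it to a $\varphi(u)$--$\varphi(v)$ path we have to link finitely many pairs of vertices, each pair within an edge-block of~$G_j$. So in each edge-block $C$ of $G_j$ we have to link finitely many such pairs, as well as the images of the ends of all edges of $G_i[B]$ if $C=\alpha(B)$. If $|C|=1$, there is nothing to do. Otherwise all non-trivial cuts of $G_j[C]$ are infinite, so the finitely many additional pairs do not affect (C1) and~(C2). Key Lemma~\ref{key:cut} provides edge-disjoint paths in $G_j[C]$ for all the pairs, and hence $G_i\le G_j$.
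\end{proof}

\begin{thebibliography}{99}

\bibitem{A03} T.~Andreae, \emph{On immersions of uncountable graphs}, J. Combin. Theory Ser. B \textbf{87} (2003), 130--137.

\bibitem{A08} T.~Andreae, \emph{On self-immersions of infinite graphs}, J. Graph Theory \textbf{58} (2008), 275--285.

\bibitem{BO} M.~Barnes and B.~Oporowski, \emph{A note on immersion intertwines of infinite graphs}, arXiv:1508.05378.

\bibitem{Diestel} R.~Diestel, \emph{Graph Theory}, 5th ed., Springer, 2017.

\bibitem{GP} F.~Galvin and K.~Prikry, \emph{Borel sets and Ramsey's theorem}, J. Symbolic Logic \textbf{38} (1973), 193--198.

\bibitem{Halin} R.~Halin, \emph{Simplicial decompositions of infinite graphs}, Ann. Discrete Math. \textbf{3} (1978), 93--109.

\bibitem{Jech} T.~Jech, \emph{Set Theory}, third millennium ed., Springer, 2003.

\bibitem{KK} P.~Knappe and J.~Kurkofka, \emph{The immersion-minimal infinitely edge-connected graph}, J. Combin. Theory Ser. B \textbf{164} (2024), 492--516.

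\bibitem{Komjath} P.~Komj\'ath, \emph{A note on minors of uncountable graphs}, Math. Proc. Cambridge Philos. Soc. \textbf{117} (1995), 7--9.

\bibitem{Kriz89} I.~K\v r\'i\v z, \emph{Well-quasiordering finite trees with gap-condition. Proof of Harvey Friedman's conjecture}, Ann. of Math. \textbf{130} (1989), 215--226.

\bibitem{Kriz95} I.~K\v r\'i\v z, \emph{The structure of infinite Friedman trees}, Adv. Math. \textbf{115} (1995), 141--199.

\bibitem{Kurkofka} J.~Kurkofka, \emph{Every infinitely edge-connected graph contains the Farey graph or $T_{\aleph_0}*t$ as a minor}, Math. Ann. \textbf{382} (2022), 1881--1900.

\bibitem{Laviolette} F.~Laviolette, \emph{Decompositions of infinite graphs I: bond-faithful decompositions}, J. Combin. Theory Ser. B \textbf{94} (2005), 259--277.

\bibitem{NW65} C.~St.~J.~A. Nash-Williams, \emph{On well-quasi-ordering infinite trees}, Proc. Cambridge Philos. Soc. \textbf{61} (1965), 697--720.

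\bibitem{Oporowski} B.~Oporowski, \emph{A counterexample to Seymour's self-minor conjecture}, J. Graph Theory \textbf{14} (1990), 521--524.

\bibitem{Pitz} M.~Pitz, \emph{A note on minor antichains of uncountable graphs}, arXiv:2005.05816.

\bibitem{PRS} M.~Pitz, L.~Real and R.~Schaut, \emph{The unavoidable minor in graphs of uncountable edge-connectivity}, arXiv:2611.13390.

\bibitem{RS} N.~Robertson and P.~Seymour, \emph{Graph minors XXIII. Nash-Williams' immersion conjecture}, J. Combin. Theory Ser. B \textbf{100} (2010), 181--205.

\bibitem{Simpson} S.~G. Simpson, \emph{Bqo theory and Fra\"iss\'e's conjecture}, in: R.~Mansfield and G.~Weitkamp, Recursive Aspects of Descriptive Set Theory, Oxford University Press, 1985, Chapter~9.

\bibitem{Soukup} L.~Soukup, \emph{Elementary submodels in infinite combinatorics}, Discrete Math. \textbf{311} (2011), 1585--1598.

\bibitem{Stone} A.~H. Stone, \emph{On $\sigma$-discreteness and Borel isomorphism}, Amer. J. Math. \textbf{85} (1963), 655--666.

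\bibitem{Thomas} R.~Thomas, \emph{A counter-example to `Wagner's conjecture' for infinite graphs}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 55--57.

\end{thebibliography}

\end{document}
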